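\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wchi}{\widetilde{\chi}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
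\DeclareMathOperator{\Gal}{Gal}

\title{The Full $K(2)$-Local Picard Group at the Prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Picard group of the $K(2)$-local category at the prime $2$ is
$\ZZ_2^2\times\ZZ/3\times\ZZ/16\times\ZZ/8\times\ZZ/4\times(\ZZ/2)^3$.
The main step is to realize the top exterior power of $E^0BC_2$ by an invertible spectrum, which turns out to have order $16$. This settles the last open case of the surjectivity of the map to the algebraic Picard group. We also solve the extension problem at $p=2$ for all heights: the extension never splits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper computes the Picard group $\Pic_2$ of the $K(2)$-local stable homotopy category at $p=2$, the one prime at which it was not known. The answer, Theorem~\ref{thm:pic}, is
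\[
\Pic_2\cong \ZZ_2^2\times\ZZ/3\times\ZZ/16\times\ZZ/8\times\ZZ/4\times(\ZZ/2)^3 .
\]
It is more informative to group the factors by their origin:
\begin{equation}\label{eq:grouped}
\Pic_2\cong\big[\ZZ_2^2\times\ZZ/3\big]\times\big[\ZZ/8\times(\ZZ/2)^2\big]\times\big[\ZZ/2\times\ZZ/4\big]\times\ZZ/16 .
\end{equation}
The first bracket is detected by Morava $E$-theory and the second is invisible to it. The third comes from sign characters of the Morava stabilizer group. The last factor is generated by a new invertible spectrum.

Let $E$ be Morava $E$-theory of height $n$ at a prime $p$, with its action of the stabilizer group $\GG_n$. Following Hopkins, Mahowald and Sadofsky \cite{HMS}, one studies $\Pic_n$ through the exact sequence
\[
0\longrightarrow\kappa_n\longrightarrow\Pic_n\xrightarrow{\ \varepsilon\ }\Pic_n^{\alg},
\]
where $\varepsilon$ sends a spectrum to its Morava module and $\kappa_n$ is the exotic Picard group. There are four things to find: the target of $\varepsilon$, its kernel, its image, and the extension. At height $2$ all four are known for odd primes; see \cite{Lader} and \cite{GHMR}.

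At $n=p=2$ the first two are known. Beaudry, Bobkova, Goerss, Henn, Pham and Stojanoska \cite{Exotic} proved that $\kappa_2\cong(\ZZ/8)^2\times(\ZZ/2)^3$. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} computed $\Pic_n^{\alg}$ for all $n$ and $p$; the case $n=p=2$ was also obtained in unpublished work of Henn. It is shown in \cite{BSSW} that $\varepsilon$ is onto unless $n=p=2$. In that case $\Pic_2^{\alg}$ has an additional, ``anomalous'' summand $\ZZ/2$, and its realizability is left open in \cite[Remark 2.8.2]{BSSW}. We identify the missing class and realize it.

\begin{thm}\label{thm:intro-X}
Let $n=p=2$. There is an invertible $K(2)$-local spectrum $X$ with $E_0X\cong\Lambda^4_{E_0}(E^0BC_2)$ as Morava modules. The class $\varepsilon(X)$ has order $2$, while $X$ has order $16$. The map $\varepsilon$ is onto.
\end{thm}

The proof is by descent, in the style of \cite{MS} and \cite{Mor}. Descent along $E$ produces a long list of obstruction groups, many of them outside the computed range of $H^*(\GG_2,E_*)$. We descend along $E^{hG_{24}}$ instead. Henn's centralizer resolution \cite{Henn07,Henn19} then shows that there are only two obstruction groups. (Finite resolutions were used to build invertible spectra at $p=3$ in \cite{GHMR}, which is the closest precedent.) The second group vanishes, by a residue argument. The first is detected after inverting $v_1$, by calculations from \cite{BGH} and \cite{Exotic}. But once $v_1$ is inverted, $E^0BC_2$ becomes a product of two algebras of rank two, and the determinant of such an algebra is realized by the cofiber of its unit. So the first obstruction vanishes too.

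The third bracket of \eqref{eq:grouped} has an analogue at every height. Let $\sigma$ be the sign representation of $C_2$, pulled back to $\GG_n$ along the determinant modulo $4$, and let $J$ be the $J$-construction of \cite{Exotic}. The authors of \cite{Exotic} suggest that $Q=J(2\sigma-2)\in\kappa_n$ is non-trivial for all $n$. They prove this for $n=2$ and note that for odd $n$ it follows from \cite{HLS}. We prove it in general, using a recent theorem of Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou \cite{Coheight}.

\begin{thm}\label{thm:intro-Q}
Let $p=2$. For all $n\geq1$ we have $Q\notin2\kappa_n$. For $n\geq3$,
\[
\Pic_n\cong\ZZ_2^2\times\ZZ/(2^n-1)\times\ZZ/2\times\frac{\kappa_n\times\ZZ}{\langle(Q,-2)\rangle}.
\]
\end{thm}

\begin{cor}\label{cor:intro}
For every $n\geq 1$ and every prime $p$, the map $\varepsilon$ is onto. It splits if and only if $p$ is odd.
\end{cor}

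We do not compute $\kappa_n$ for $n\geq3$. At height $2$ the calculation of $\kappa_2$ in \cite{Exotic} is an input, and the preprint \cite{Coheight} is not used. All isomorphisms and splittings above are of abstract groups.

\subsection*{Notation}
The prime is $2$ unless stated otherwise. We write $S=L_{K(n)}S^0$, and smash products are $K(n)$-localized. Group cohomology and maps out of profinite objects are continuous. Picard groups are written additively. The less standard notation is introduced in the following places.
\begin{enumerate}
\item $R^{[\bullet]}$ and the obstructions $\partial$ and $d$: Section~\ref{sec:descent}.
\item $\cE_G(Y)$ and $Z_k$: Section~\ref{sec:profinite}.
\item $J_\chi$, $Q$ and $B$: Section~\ref{sec:sign}.
\item $\cL$: Definition~\ref{def:L}.
\item $T$ and $\cH^{s,t}$: Section~\ref{sec:vanishing}.
\end{enumerate}

\part{Results for General $n$}

\section{The $K(n)$-local category}\label{sec:background}

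Here we fix conventions, recall the algebraic Picard group, and set up the obstruction theory.

\subsection{Morava modules}
Let $\Gamma_n$ be the Honda formal group if $n\neq2$, and the formal group of $y^2+y=x^3$ if $n=2$. Let $E$ be its Lubin--Tate theory over $\FF_{2^n}$. Thus $E_*=\WW[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ with $\WW=W(\FF_{2^n})$ and $|u|=-2$, and $E_2$ is the module of invariant differentials. We have $\GG_n=\Sb_n\rtimes\Gal$ and $H^0(\GG_n,E_0)=\ZZ_2$.

The determinant $\GG_n\to\ZZ_2^\times$ gives surjections
\[
\zeta\colon\GG_n\to\ZZ_2^\times/\{\pm1\}\cong\ZZ_2,\qquad
\chi\colon\GG_n\to(\ZZ/4)^\times=C_2 .
\]
Put $\GG_n^1=\ker\zeta$ and $\Sb_n^1=\Sb_n\cap\GG_n^1$, and fix $\psi\in\Sb_n$ with $\zeta(\psi)=1$. We also write $\zeta$ for the associated class in $H^1(\GG_n,E_0)$, which is a permanent cycle \cite{DH}. The Bockstein of $\chi$ is $\wchi\in H^2(\GG_n,E_0)$, and $\eta\in H^1(\GG_n,E_2)$ detects the Hopf map. Even invertible Morava modules are classified by $H^1(\GG_n,E_0^\times)$.

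\begin{thm}[{\cite[Theorem A and \S2.2]{BSSW}}]\label{thm:BSSW}
Let $n\geq2$ and $p=2$. Then
\[
\Pic_n^{\alg}\cong\ZZ_2^2\times\ZZ/(2^n-1)\times(\ZZ/2)^e,
\]
with $e=3$ for $n=2$ and $e=2$ for $n\geq3$. For $n\geq3$ the map $\varepsilon$ is onto. For $n=2$ its image is a direct summand of index at most $2$. If $p$ is odd, then $\varepsilon$ is onto and $\Pic_n^{\alg}$ has no $p$-torsion. At all primes $\kappa_n$ is killed by a power of $p$.
\end{thm}

A pure subgroup of bounded exponent in an abelian group is a direct summand. Hence the torsion subgroup of $\Pic_n$ is a direct summand.

\subsection{Descent}\label{sec:descent}
Let $R^\bullet$ be a cosimplicial $\mathbb{E}_\infty$-ring. The group
\[
\pi_{-1}\Tot\gl R^\bullet=\pi_0\Tot B\mathrm{GL}_1R^\bullet
\]
classifies cartesian $R^\bullet$-modules that are levelwise free of rank one. The fiber sequence $\tau_{\geq1}\gl\to\gl\to H\pi_0\gl$ gives an exact sequence
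\begin{equation}\label{eq:partial}
\pi_{-1}\Tot\gl R^\bullet\longrightarrow\pi^1(\pi_0R^\bullet)^\times\xrightarrow{\ \partial\ }\pi_{-2}\Tot\tau_{\geq1}\gl R^\bullet,
\end{equation}
in which the first map takes a module to the descent datum on its $\pi_0$. If $\pi_1R^\bullet=0$, we may follow $\partial$ by the truncation $\tau_{\geq1}\gl R^\bullet\to\Sigma^2H\pi_2R^\bullet$. This defines the \emph{primary obstruction}
\[
d\colon\pi^1(\pi_0R^\bullet)^\times\longrightarrow\pi^4\pi_2R^\bullet .
\]
Both $\partial$ and $d$ are natural in $R^\bullet$.

For a $K(n)$-local $\mathbb{E}_\infty$-ring $R$, write $R^{[a]}=R^{\wedge(a+1)}$. For $R^\bullet=E^{[\bullet]}$ the primary obstruction is a map
\[
d\colon H^1(\GG_n,E_0^\times)\longrightarrow H^4(\GG_n,E_2).
\]
The ring $E$ is descendable in the $K(n)$-local category, and so is any $R$ with a ring map to $E$ \cite[\S\S3, 10]{Mathew}. This has two consequences. First, the $E$-based Adams spectral sequence has a horizontal vanishing line on a finite page, with both independent of the spectrum. Second, for such $R$, the $K(n)$-local category is equivalent to the category of cartesian $K(n)$-local $R^{[\bullet]}$-modules. In particular, $\pi_{-1}\Tot\gl R^{[\bullet]}$ is the group of those $X\in\Pic_n$ with $R\wedge X\simeq R$ as $R$-modules.

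\section{Fixed points indexed by profinite sets}\label{sec:profinite}

The smash powers of $E^{hF}$, for $F$ finite, are profinite families of fixed point spectra. The lemmas of this section let us treat them one orbit at a time. They are used in Section~\ref{sec:vanishing}.

Let $G\subseteq\GG_n$ be closed. For a finite $G$-set $Y$, put
\[
\cE_G(Y)=F(Y_+,E^{hU})^{hG/U},
\]
where $U\subseteq G$ is any open normal subgroup acting trivially on $Y$. By a \emph{profinite $G$-set} we mean a sequential limit $Y=\lim Y_i$ of finite ones, and we let $\cE_G(Y)$ be the $K(n)$-local colimit of the $\cE_G(Y_i)$. By \cite{DH} we have $\cE_G(G/F)=E^{hF}$ and $E_*\cE_G(Y)=\map(\GG_n\times_GY,E_*)$. Comparing Morava modules gives
\begin{equation}\label{eq:powers}
(E^{hF})^{[a]}\wedge E^{hG}\simeq\cE_G\big((\GG_n/F)^{a+1}\big).
\end{equation}

Choose a cofinal tower of type $n$ generalized Moore spectra $Z_k$, with $E_*Z_k=E_*/I_k$. Every $K(n)$-local spectrum $W$ is the limit of the $W\wedge Z_k$ \cite{HS}. Put $M^k_t(Y)=\pi_t(\cE_G(Y)\wedge Z_k)$. The $E$-based Adams spectral sequence reads
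\begin{equation}\label{eq:ASS}
E_2^{q,t}(Y,k)=H^q\big(G,\map(Y,E_t/I_k)\big)\Longrightarrow M^k_{t-q}(Y).
\end{equation}

Call a contravariant functor from profinite $G$-sets to abelian groups \emph{finitary} if it takes finite disjoint unions to products and sequential limits to colimits. Kernels, images and cokernels of maps of finitary functors are finitary. Since $Z_k$ has type $n$, the functor $M^k_t$ is finitary. So is every page of \eqref{eq:ASS}, including $E_\infty$ by the uniform vanishing line.

\begin{lem}\label{lem:orbits}
If a finitary functor $M$ vanishes on every orbit in $Y$, then $M(Y)=0$.
\end{lem}

\begin{proof}
Let $m\in M(Y)$. Each orbit is the intersection of its invariant clopen neighborhoods, so $m$ vanishes on one of them. By compactness, $Y$ has a finite partition into invariant clopen sets on which $m$ vanishes.
\end{proof}

\begin{lem}\label{lem:ML}
Suppose the stabilizers of $Y$ are finite and lie in finitely many conjugacy classes.
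\begin{enumerate}
\item The tower $\{M^k_t(Y)\}_k$ is Mittag-Leffler, with limit $\pi_t\cE_G(Y)$.
\item If $\pi_0E^{hF}\to E_0^F$ is bijective for every stabilizer $F$, then $\pi_0\cE_G(Y)\to\map(Y,E_0)^G$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
For $F$ finite, $M^k_t(G/F)$ is finite, by \eqref{eq:ASS} and the vanishing line. So for fixed $k$, the images of $M^l_t\to M^k_t$ stabilize simultaneously on all orbits in $Y$. By Lemma~\ref{lem:orbits} they stabilize on $Y$. This proves (1).

For (2), consider the kernel and the cokernel of $M^k_0\to\map(-,E_0/I_k)^G$. On each orbit these are towers of finite groups with limit zero, so they are pro-zero. Applying Lemma~\ref{lem:orbits} to the images of the transition maps shows that they are pro-zero on $Y$. Now take the limit.
\end{proof}

The $E_2$-term of \eqref{eq:ASS} depends only on the module $\ZZ_2[[Y]]$, since $\map(Y,E_t/I_k)=\Hom(\ZZ_2[[Y]],E_t/I_k)$. The next lemma extends this to later pages. The idea is that of Yoshida's description of cohomological Mackey functors \cite{Yoshida}.

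\begin{lem}\label{lem:additive}
For any continuous $G$-module map $\ZZ_2[[Y]]\to\ZZ_2[[Y']]$, the induced map $E_2(Y',k)\to E_2(Y,k)$ is a map of spectral sequences. Hence $E_\infty^{q,t}(Y,k)$ is an additive functor of $\ZZ_2[[Y]]$, naturally in $k$.
\end{lem}

\begin{proof}
Choose $m$ with $2^m\in I_k$. For each finite quotient $Y'_i$, the composite to $\ZZ/2^m[Y'_i]$ factors through some $\ZZ/2^m[Y_j]$. As the pages are finitary, it is enough to treat an equivariant map $\ZZ/2^m[Y_j]\to\ZZ/2^m[Y'_i]$. Its matrix is an integer combination of characteristic functions of orbits $O\subseteq Y_j\times Y_i'$. The map given by $O$ is realized by the equivariant stable map
\[
\Sigma^\infty_+Y_j\xrightarrow{\ \mathrm{tr}\ }\Sigma^\infty_+O\longrightarrow\Sigma^\infty_+Y'_i .
\]
This induces a map $\cE_G(Y_i')\to\cE_G(Y_j)$, and so a map of Adams spectral sequences.
\end{proof}

\section{The sign characters}\label{sec:sign}

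In this section we realize the characters $\chi$ and $(-1)^\zeta$ by invertible spectra, identify the squares of those spectra, and prove Theorem~\ref{thm:intro-Q}.

\subsection{Two invertible spectra}
For a virtual real representation $V$ of $C_2$, let $\GG_n$ act on $S^V$ through $\chi$ and put $J(V)=(E\wedge S^V)^{h\GG_n}$. By \cite[\S5]{Exotic}, $J$ is a homomorphism $RO(C_2)\to\Pic_n$, and $E_*J(V)=E_*S^V$ with the diagonal action. Put
\[
J_\chi=J(\sigma-1),\qquad Q=2J_\chi\in\kappa_n .
\]
Then $\varepsilon(J_\chi)$ is the class of the character $\chi\colon\GG_n\to\{\pm1\}\subseteq E_0^\times$.

Let $B$ be the fiber of $\psi+1\colon E^{h\GG_n^1}\to E^{h\GG_n^1}$. This is an instance of the twisting construction of \cite{GHMR,Westerland}.

\begin{lem}\label{lem:B}
The spectrum $B$ is invertible, $\varepsilon(B)$ is the class of $(-1)^\zeta$, and $2B=0$. The classes $\varepsilon(J_\chi)$ and $\varepsilon(B)$ generate a subgroup $(\ZZ/2)^2$.
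\end{lem}

\begin{proof}
Let $\ZZ$ act on $R=E^{h\GG_n^1}$ through $\psi$, so that $R^{h\ZZ}\simeq S$. Let $S^-$ be $S^0$ with the generator of $\ZZ$ acting by $-1$. Then $B\simeq(R\wedge S^-)^{h\ZZ}$. The action on $S^-\wedge S^-$ is trivial, so multiplication gives a map $B\wedge B\to S$. On $E_*R=\map(\ZZ_2,E_*)$ the operator $\psi+1$ is onto, and its kernel is free on the function $t\mapsto(-1)^t$. This identifies $E_*B$ and shows that $B\wedge B\to S$ is an equivalence.

Suppose a sign character is the coboundary of $f\in E_0^\times$. Then $f^2\in E_0^{\GG_n}=\ZZ_2$, so $f\in\WW$ and the character is trivial on $\Sb_n$. This is not the case for $\chi$, for $(-1)^\zeta$, or for their product.
\end{proof}

\subsection{The class $\eta\wchi$}
Let $n\geq2$ and $k=\overline{\FF}_2$. Over the $E_0$-algebra $k((u_{n-1}))$, in which $2,u_1,\dots,u_{n-2}$ vanish, the universal deformation has height $n-1$. Let $\KK$ be the completion of the Galois extension of this field that classifies isomorphisms with the Honda formal group of height $n-1$. The field $\KK$ has commuting continuous actions of $\Sb_n$ and of the automorphism group $\Sb_{n-1}$ of that Honda formal group. The first preserves the tautological isomorphism. The second is the Galois action, and changes the isomorphism by composition.

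\begin{thm}[{\cite[Theorem D]{Coheight}}]\label{thm:coheight}
Let $S\Sb_n\subseteq\Sb_n$ be the kernel of the determinant. Then $H^0(S\Sb_n,\KK)=k$, and $H^i(S\Sb_n,\KK)=0$ for $0<i<n$.
\end{thm}

\begin{prop}\label{prop:etachi}
For all $n\geq1$ the class $\eta\wchi\in H^3(\GG_n,E_2)$ is non-zero.
\end{prop}

\begin{proof}
For $n=1$ it restricts to the generator of $H^3(\{\pm1\},E_2)$. For $n=2$ see Theorem~\ref{thm:input} below. Let $n\geq3$. The group $S\Sb_n$ is the kernel of $\chi\colon\Sb_n^1\to C_2$. So Theorem~\ref{thm:coheight} and the Hochschild--Serre spectral sequence show that $H^2(\Sb_n^1,\KK)$ is one-dimensional over $k$, spanned by $\chi^2$. This is the image of $\wchi$. The group $\Sb_{n-1}$ acts trivially on this space, because its classes are represented by cocycles with values in $k$.

Let $V=\widetilde{E}^2(\mathbb{CP}^2)$. Multiplication by $\eta$ is the connecting map of
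\[
0\longrightarrow E_2\longrightarrow V\longrightarrow E_0\longrightarrow0 .
\]
If $I$ is the augmentation ideal of the formal group, then $V=(I/I^3)\otimes(I/I^2)^{-1}$. Over $\KK$ the tautological isomorphism provides a coordinate $x$ fixed by $\Sb_n$. Hence $V\otimes_{E_0}\KK$ has the $\Sb_n$-invariant basis $e_1=x\otimes x^{-1}$, $e_2=x^2\otimes x^{-1}$, and
\[
H^2(\Sb_n^1,V\otimes_{E_0}\KK)=k\,\chi^2e_1\oplus k\,\chi^2e_2 .
\]
Let $g\in\Sb_{n-1}$ be the sum of the identity and the Frobenius endomorphism. Then $gx\equiv x+x^2$ modulo $x^3$, so $ge_1=e_1+e_2$ and $ge_2=e_2$.

If $\eta\wchi=0$, then $\wchi$ lifts to $H^2(\GG_n,V)$. The image of the lift in the displayed group has the form $\chi^2e_1+c\chi^2e_2$. It is fixed by $g$, because $g$ fixes the image of $V$ in $V\otimes\KK$. But no class of this form is fixed by $g$.
\end{proof}

\subsection{The extension}

\begin{proof}[Proof of Theorem~\ref{thm:intro-Q}]
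For $W\in\kappa_n$ with invariant generator $\iota\in E_0W$, write $d_3(\iota)=\phi_3(W)\iota$ in the $E$-based Adams spectral sequence. This defines a homomorphism $\phi_3\colon\kappa_n\to H^3(\GG_n,E_2)$ \cite[\S3.3]{Exotic}. The target is killed by $2$, since the central element $-1$ acts on $E_2$ by $-1$. So for the first claim it is enough to show $\phi_3(Q)\neq0$.

We follow the argument given for $n=2$ in \cite[\S11]{Exotic}. Let $V=2\sigma-2$. The map $(S^V)^{hC_2}\to Q$ is compatible with a map of spectral sequences
\[
H^s(C_2,\pi_tS^V)\longrightarrow H^s(\GG_n,E_tQ)
\]
taking a generator $j\in\pi_0S^V$ to $\iota$. The inclusion of fixed points $a\colon S^{-2}\to S^V$ is detected by the Euler class $\gamma j$, where $\gamma$ generates $H^2(C_2,\ZZ)$. Its image in $\pi_{-2}Q$ is therefore represented by $\wchi\iota$. By \cite[\S11.1]{Exotic} we have $d_2(j)=\eta\gamma j$, so $\eta a$ has filtration at least $3$. The map $\pi_2S^0\to E_2$ is zero, so the image of $\eta a$ in $\pi_{-1}Q$ has filtration at least $4$. Thus $\eta\wchi\iota$ is a boundary. It is non-zero by Proposition~\ref{prop:etachi}, and only a multiple of $\iota$ can hit it. Hence $\phi_3(Q)=\eta\wchi\ne0$.

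Now let $n\geq3$. By Theorem~\ref{thm:BSSW}, $\Pic_n$ is the product of $\ZZ_2^2\times\ZZ/(2^n-1)$ and its $2$-primary torsion subgroup. By Lemma~\ref{lem:B}, that subgroup is an extension of $(\ZZ/2)^2$ by $\kappa_n$, in which $B$ and $J_\chi$ lift a basis. The relations $2B=0$ and $2J_\chi=Q$ determine the extension.
\end{proof}

\part{Computations at $n=p=2$}

From now on $n=2$. Let $G_{24}=Q_8\rtimes C_3\subseteq\Sb_2^1$ be the automorphism group of the curve $y^2+y=x^3$ over $\FF_4$. It has subgroups $C_2=\{\pm1\}$, $C_4$ and $C_6$. Put $G_{24}'=\psi G_{24}\psi^{-1}$.

\section{The anomalous Morava module}\label{sec:L}

Here we write down the missing element of $\Pic_2^{\alg}$ and show that its primary obstruction vanishes after inverting $v_1$.

\begin{defn}\label{def:L}
Let $\cA=E^0BC_2$, the ring of functions on the $2$-torsion of the universal deformation. It is free of rank $4$ over $E_0$. Define $\cL=\Lambda^4_{E_0}\cA$, with the induced action of $\GG_2$.
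\end{defn}

\begin{prop}\label{prop:L}
The Morava module $\cL^{\otimes2}$ is trivial. After restriction to $G_{24}$, the module $\cL\otimes_{E_0}E_{12}$ is trivial and $\cL$ is not.
\end{prop}

\begin{proof}
Since $2$ is a prime element of $E_0$, every unit of $E_0[1/2]$ is a power of $2$ times a unit of $E_0$. So an equivariant line bundle that becomes trivial after inverting $2$ is trivial. The algebra $\cA[1/2]$ is \'etale, so the discriminant of its trace form trivializes $\cL^{\otimes2}[1/2]$. This proves the first claim.

The universal deformation is the formal group of a Weierstrass curve $C$ over $E_0$, and the action of $G_{24}$ comes from a semilinear action on $C$. The special fiber is supersingular, so $\operatorname{Spec}\cA=C[2]$. With the usual Weierstrass notation,
\[
\cA[1/2]=E_0[1/2]\times E_0[1/2][x]/(4x^3+b_2x^2+2b_4x+b_6).
\]
Let $e$ and $e'$ be the units of the two factors. Then $\delta=e\wedge e'\wedge xe'\wedge x^2e'$ generates $\cL[1/2]$. Let $\theta\in E_2$ be the Weierstrass differential. For $g\in G_{24}$ there are $\mu\in E_0^\times$ and $r\in E_0$ with $gx=\mu^2x+r$ and $g\theta=\mu^{-1}\theta$. Hence $g\delta=\mu^6\delta$, and $\delta\otimes\theta^6$ is an invariant generator of $(\cL\otimes E_{12})[1/2]$.

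Finally, $H^0(G_{24},E_{12})$ is generated over $H^0(G_{24},E_0)$ by the modular form $c_6$ \cite[\S2]{BG}, and $c_6$ vanishes modulo $(2,u_1)$. So $E_{12}$, and with it $\cL$, is non-trivial over $G_{24}$.
\end{proof}

\begin{prop}\label{prop:K1}
The class $d(\cL)\in H^4(\GG_2,E_2)$ maps to zero in $v_1^{-1}H^4(\GG_2,E_*/2)$.
\end{prop}

\begin{proof}
Let $R^b=L_{K(1)}E^{[b]}$, so that $\pi_*R^b=\map(\GG_2^b,E_*)[u_1^{-1}]^\wedge_2$. Then $\pi^4(\pi_*R^\bullet/2)=v_1^{-1}H^4(\GG_2,E_*/2)$. By \eqref{eq:partial} and the naturality of $d$, it is enough to realize the base change of $\cL$ by a cartesian $R^\bullet$-module.

Let $A^b=F(BC_{2+},E^{[b]})\otimes_{E^{[b]}}R^b$, where the tensor product is not localized. This is a cartesian $\mathbb{E}_\infty$-$R^\bullet$-algebra, and $\pi_0A^\bullet$ is the base change of $\cA$. Write $\cA=E_0[z]/f(z)$, where $f$ is the Weierstrass polynomial of the $2$-series. Modulo $2$ the $2$-series is a power series in $z^2$, whose leading coefficient is a unit multiple of $u_1$. Hence
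\[
f(z)\equiv z^2(z^2+cu_1)\pmod 2
\]
for a unit $c$. The two factors are coprime once $u_1$ is inverted. By Hensel's lemma, $\pi_0A^0$ is a product of two algebras, each free over $\pi_0R^0$ on $1$ and $z$. By base change the same holds for every $\pi_0A^b$.

The unit of the second factor is the only idempotent whose reduction modulo $2$ generates the square of the augmentation ideal. It is therefore preserved by all cosimplicial operators. Inverting this idempotent and its complement gives a decomposition $A^\bullet\simeq A_0^\bullet\times A_1^\bullet$ of cartesian $R^\bullet$-algebras.

Let $N_i^\bullet$ be the cofiber of the unit $R^\bullet\to A_i^\bullet$. It is cartesian and levelwise free of rank one, and $a\mapsto1\wedge a$ identifies $\pi_0N_i^\bullet$ with $\Lambda^2\pi_0A_i^\bullet$. Therefore $N_0^\bullet\otimes_{R^\bullet}N_1^\bullet$ realizes $\Lambda^4\pi_0A^\bullet$.
\end{proof}

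\section{The centralizer resolution and a vanishing theorem}\label{sec:vanishing}

Let $T=E^{hG_{24}}$ and $Y=\GG_2/G_{24}$. For a $K(2)$-local spectrum $W$ put
\[
\cH^{s,t}(W)=\pi^s\pi_t(T^{[\bullet]}\wedge W),\qquad \cH^{s,t}=\cH^{s,t}(S).
\]
The obstructions to descent along $T$ lie in the groups $\cH^{t+2,t}$ with $t\geq1$. We first identify $\pi_0T^{[\bullet]}$, and then show in Theorem~\ref{thm:vanishing} that these groups vanish for $t\geq2$.

\subsection{Recollections}
We need the following standard calculations; see \cite[\S2]{BG} and \cite{MR}.

\begin{prop}\label{prop:finite}\leavevmode
\begin{enumerate}
\item For $F=C_2$, $C_4$, $C_6$ or $G_{24}$, the map $\pi_0E^{hF}\to E_0^F$ is bijective.
\item We have $\pi_{-1}T=0$. There is an equivalence of $T$-modules $\Sigma^mT\simeq T$ if and only if $192$ divides $m$.
\item For $F=C_2$ or $C_6$, the homotopy fixed point spectral sequence of $E^{hF}$ has $E_\infty^{2,4}=H^2(F,E_4)$, and $E_\infty^{q,q+2}=0$ for $q\neq2$.
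\end{enumerate}
\end{prop}

Part (3) is read off as follows. We have $H^*(C_2,E_*)=E_0[u^{\pm2},\alpha]/(2\alpha)$ with $\alpha\in H^1(C_2,E_2)$. The differentials are $E_0[\alpha]$-linear and are generated, up to units, by $d_3(u^{-2})=u_1\alpha^3$ and $d_7(u^{-4})=\alpha^7$. Stem $2$ consists of the groups $(E_0/2)\alpha^{4m+2}u^{2m}$ for $m\geq0$. Only the one with $m=0$ survives, and it survives entirely. For $C_6$, take $C_3$-invariants.

\begin{thm}[{\cite[Theorem 6.1.6]{BGH}}]\label{thm:constants}
For $G=\Sb_2^1$ and $G=\GG_2$, the map $H^*(G,\WW)\to H^*(G,E_0)$ is an isomorphism.
\end{thm}

By the five lemma the same holds modulo $2$. It also follows that $H^1(\GG_2,E_0)=\ZZ_2\{\zeta\}$.

\begin{thm}[Henn {\cite[\S3.4]{Henn07}, \cite{Henn19}}; see also {\cite[\S3]{BG}}]\label{thm:Henn}
The trivial $\ZZ_2[[\Sb_2^1]]$-module $\ZZ_2$ has a resolution $0\to P_3\to P_2\to P_1\to P_0\to\ZZ_2\to0$ with
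\begin{align*}
P_0&=\ZZ_2[[\Sb_2^1/G_{24}]]\oplus\ZZ_2[[\Sb_2^1/G'_{24}]], & P_2&=\ZZ_2[[\Sb_2^1/C_2]],\\
P_1&=\ZZ_2[[\Sb_2^1/C_6]]\oplus\ZZ_2[[\Sb_2^1/C_4]], & P_3&=\ZZ_2[[\Sb_2^1/C_6]].
\end{align*}
It is an $\mathcal{F}$-resolution: it splits continuously over every finite subgroup of $\Sb_2^1$.
\end{thm}

\subsection{The ring $\pi_0T^{[\bullet]}$}

\begin{prop}\label{prop:pi0}
The map $T\to E$ induces injections
\[
\cH^{1,0}\longrightarrow H^1(\GG_2,E_0),\qquad
\pi^1(\pi_0T^{[\bullet]})^\times\longrightarrow H^1(\GG_2,E_0^\times).
\]
In each case the image is the kernel of restriction to $G_{24}$.
\end{prop}

\begin{proof}
The stabilizers of $Y^{a+1}$ are intersections of conjugates of $G_{24}$, so they contain $-1$. Inside the endomorphism ring of $\Gamma_2$ we have
\[
G_{24}=Q_8\cup\{(\pm1\pm i\pm j\pm k)/2\}.
\]
So two conjugates of $G_{24}$ with the same Sylow $2$-subgroup are equal, and $Q_8$ is not a stabilizer. Every stabilizer is thus conjugate to $C_2$, $C_4$, $C_6$ or $G_{24}$. By \eqref{eq:powers}, Lemma~\ref{lem:ML}(2) and Proposition~\ref{prop:finite}(1),
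\[
\pi_0T^{[\bullet]}=\map(Y^{\bullet+1},E_0)^{\GG_2}.
\]
This is a subcomplex of the homogeneous cochain complex $\pi_0E^{[\bullet]}$. Its $1$-cocycles are the crossed homomorphisms that vanish on $G_{24}$. If such a crossed homomorphism is the coboundary of $m\in E_0$, then $m$ is fixed by $G_{24}$, so $m$ lies in the subcomplex. A class that restricts to zero on $G_{24}$ has a representative vanishing on $G_{24}$. This proves the claim for $E_0$, and the argument for $E_0^\times$ is the same.
\end{proof}

\subsection{The top of the resolution}

\begin{lem}\label{lem:coinv}
The coinvariants of $E_4/2$ under $\Sb_2^1$ vanish.
\end{lem}

\begin{proof}
Let $\cO=E_0/2=\FF_4[[u_1]]$, with fraction field $K$. The Kodaira--Spencer isomorphism identifies $E_4$ with the module of continuous differentials $\Omega^1_{E_0/\WW}$. It is $\Sb_2$-equivariant up to a twist by the determinant \cite{GH}, and the twist is trivial modulo $2$. The residue pairing then identifies the Pontryagin dual of $E_4/2$ with $K/\cO$. So we must show that $K/\cO$ has no non-zero invariants.

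Let $f\in K$ satisfy $gf-f\in\cO$ for all $g\in\Sb_2^1$. By Theorem~\ref{thm:constants}, $H^1(\Sb_2^1,\FF_4)\to H^1(\Sb_2^1,\cO)$ is onto. After changing $f$ by an element of $\cO$ we may therefore assume that $gf-f\in\FF_4$ for all $g$. Then $f^4-f$ is invariant. The invariants of $\cO$ are $\FF_4$, again by Theorem~\ref{thm:constants}. The same holds for $K$, since any non-zero element of $K$ or its inverse lies in $\cO$. So $f^4-f\in\FF_4$, and hence $f\in\cO$.
\end{proof}

\begin{lem}\label{lem:top}
The map $H^2(\Sb_2^1,\Hom(P_2,E_4))\to H^2(\Sb_2^1,\Hom(P_3,E_4))$ is onto.
\end{lem}

\begin{proof}
The modules $P_2$ and $P_3$ are finitely generated and projective over $\ZZ_2[[\Sb_2^1/C_2]]$, and $H^2(C_2,E_4)=E_4/2$. So the Hochschild--Serre spectral sequence identifies our map with
\[
\Hom_\Lambda(P_2/2,E_4/2)\longrightarrow\Hom_\Lambda(P_3/2,E_4/2),\qquad\Lambda=\FF_2[[\Sb_2^1/C_2]].
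\]
Its cokernel is $D\otimes_\Lambda E_4/2$, where $D=H^3\Hom_\Lambda(P_\bullet/2,\Lambda)$.

The group $\Sb_2^1$ has a torsion-free open subgroup $U$ which is a Poincar\'e duality group of dimension $3$ \cite[Corollary 2.5.12]{Beaudry}. The complex $P_\bullet/2$ is a free resolution of $\FF_2$ over $\FF_2[[U]]$, and $\Lambda$ is coinduced from $\FF_2[[U]]$. Therefore $D\cong H^3(U,\FF_2[[U]])\cong\FF_2$, necessarily with trivial action. So the cokernel is the module of coinvariants, which vanishes by Lemma~\ref{lem:coinv}.
\end{proof}

\subsection{The vanishing theorem}

\begin{lem}\label{lem:compare}
The complexes $\ZZ_2[[Y^{\bullet+1}]]$ and $P_\bullet$ of $\ZZ_2[[\Sb_2^1]]$-modules are chain homotopy equivalent.
\end{lem}

\begin{proof}
Let $N\subseteq\GG_2$ be the product of $\Gal$ and the central subgroup $1+4\ZZ_2$. It normalizes $G_{24}$ and embeds in $\GG_2/\Sb_2^1$ with index $2$. The other coset is represented by $\psi$. So as an $\Sb_2^1$-set,
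\[
Y\cong\big(\Sb_2^1/G_{24}\sqcup\Sb_2^1/G_{24}'\big)\times N,
\]
with trivial action on $N$. Consequently each $\ZZ_2[[Y^{a+1}]]$ is a sum of modules induced from $G_{24}$ and $G_{24}'$. Each of these two groups fixes a point of $Y$, so the augmented complex splits over each of them. The complex $P_\bullet$ has the same two properties. The comparison theorem of relative homological algebra now applies.
\end{proof}

\begin{thm}\label{thm:vanishing}
We have $\cH^{s,t}=0$ for $s>4$, and $\cH^{4,2}=0$.
\end{thm}

\begin{proof}
Let $R=E^{h\Sb_2^1}$. We first show that
\begin{equation}\label{eq:half}
\cH^{s,t}(R)=0\quad\text{if $s>3$ or $(s,t)=(3,2)$.}
\end{equation}
We use Section~\ref{sec:profinite} with $G=\Sb_2^1$, so that $T^{[\bullet]}\wedge R=\cE_G(Y^{\bullet+1})$. The cochain complex $M^k_t(Y^{\bullet+1})$ has a finite filtration, of length independent of $k$, with quotients $E_\infty^{q,q+t}(Y^{\bullet+1},k)$. By Lemmas~\ref{lem:additive} and~\ref{lem:compare}, the cohomology of the $q$th quotient is
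\begin{equation}\label{eq:graded}
H^s\big(E_\infty^{q,q+t}(P_\bullet,k)\big).
\end{equation}
These groups are finite, and they vanish for $s>3$.

Inverse limits of finite groups are exact. So the limit of \eqref{eq:graded} over $k$ is the cohomology of a complex built from the groups $E_\infty^{q,q+t}$ of the spectra $E^{hF}$, where $F$ runs over the subgroups appearing in $P_\bullet$. Take $s=3$ and $t=2$. If $q\neq2$, the term in degree $3$ vanishes by Proposition~\ref{prop:finite}(3). If $q=2$, the same proposition identifies the last differential with the map of Lemma~\ref{lem:top}, which is onto. In both cases the limit of \eqref{eq:graded} is zero.

By induction over the filtration, the groups $\pi^sM^k_t(Y^{\bullet+1})$ are finite, and their limit over $k$ vanishes in the range of \eqref{eq:half}. By Lemma~\ref{lem:ML}(1) and the Milnor sequence, this limit is $\cH^{s,t}(R)$. This proves \eqref{eq:half}.

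Now consider the fiber sequence $E^{h\Sb_2}\to R\xrightarrow{\psi-1}R$. The group $G_{24}$ acts trivially on $\GG_2/\Sb_2^1$, so the projection $Y\times\GG_2/\Sb_2^1\to Y\times\GG_2/\Sb_2$ has an equivariant section. Hence the fiber sequence splits after smashing with $T$, and there are exact sequences
\[
\cH^{s-1,t}(R)\longrightarrow\cH^{s,t}(E^{h\Sb_2})\longrightarrow\cH^{s,t}(R).
\]
So the middle group vanishes if $s>4$ or $(s,t)=(4,2)$. Finally, $E^{h\Sb_2}\simeq S\vee S$ \cite[\S1]{BG}.
\end{proof}

\section{Realizing the anomalous module}\label{sec:realize}

Only the obstruction group $\cH^{3,1}$ remains. We show that it is detected after inverting $v_1$, by comparing it with the homotopy of the sphere. The input is the following.

\begin{thm}[{\cite[Lemma 8.1 and its proof]{Exotic}, based on \cite{BGH}}]\label{thm:input}
The group $\pi_{-2}S$ is $(\ZZ/2)^2$, with generators detected by $\wchi\in H^2(\GG_2,E_0)$ and $\zeta\wchi\eta\in H^4(\GG_2,E_2)$. Both classes are non-zero in $v_1^{-1}H^*(\GG_2,E_*/2)$.
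\end{thm}

\subsection{The additive and multiplicative obstructions}
Let $\Phi$ be either of the functors $\tau_{\geq1}$ and $\tau_{\geq1}\gl$ from $\mathbb{E}_\infty$-rings to spectra. Translation by $1$ identifies their underlying pointed spaces, naturally in the ring. In both cases the Bousfield--Kan spectral sequence of $\Phi(T^{[\bullet]})$ has $E_2^{s,t}=\cH^{s,t}$ for $t\geq1$, and is zero for $t\leq0$. By Theorem~\ref{thm:vanishing} it converges, and truncation to $\pi_1$ gives an isomorphism
\begin{equation}\label{eq:H31}
\pi_{-2}\Tot\Phi(T^{[\bullet]})\cong\cH^{3,1}.
\end{equation}
The composite $\Phi(T^{[\bullet]})\to\Phi(E^{[\bullet]})\to\Sigma^2H\pi_2E^{[\bullet]}$ therefore defines a homomorphism
\[
\lambda\colon\cH^{3,1}\longrightarrow H^4(\GG_2,E_2).
\]

\begin{lem}\label{lem:same}
The two choices of $\Phi$ give the same map $\lambda$.
\end{lem}

\begin{proof}
The rings $T^{[a]}\wedge E^{[b]}$ have even homotopy. Put
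\[
D^a=\Tot_b\Sigma^2H\pi_2(T^{[a]}\wedge E^{[b]}).
\]
The coaugmentation and truncation give a map $\Phi(T^{[\bullet]})\to D^\bullet$. Restricting to the diagonal and multiplying $T^{[a]}\wedge E^{[a]}\to E^{[a]}$ gives a map $\Tot D^\bullet\to\Tot\Sigma^2H\pi_2E^{[\bullet]}$. The composite of the two induces $\lambda$, and the second does not involve $\Phi$.

We have $\pi_iD^a=H^{2-i}(\GG_2,\map(Y^{a+1},E_2))$. This vanishes for $i\geq2$, because $-1\in\GG_2$ acts by $-1$ on the torsion-free coefficients. So $\Phi(T^{[\bullet]})\to D^\bullet$ is a map from a levelwise $1$-connective object to a levelwise $1$-truncated one. It factors through a map $\Sigma H\pi_1T^{[\bullet]}\to D^\bullet$, and this is determined up to homotopy by its effect on $\pi_1$. That effect can be computed on underlying spaces, where the two functors agree.
\end{proof}

\begin{prop}\label{prop:injective}
The composite $\cH^{3,1}\xrightarrow{\lambda}H^4(\GG_2,E_2)\to v_1^{-1}H^4(\GG_2,E_*/2)$ is injective.
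\end{prop}

\begin{proof}
Take $\Phi=\tau_{\geq1}$. Since $\Tot T^{[\bullet]}\simeq S$, there is an exact sequence
\[
\pi_{-1}S\longrightarrow\pi_{-1}\Tot\tau_{\leq0}T^{[\bullet]}\longrightarrow\cH^{3,1}\longrightarrow\pi_{-2}S .
\]
As $\pi_{-1}T=0$, the second group is $\cH^{1,0}$. By Proposition~\ref{prop:pi0} it injects into $H^1(\GG_2,E_0)=\ZZ_2\{\zeta\}$. Since $\zeta$ is a permanent cycle, $\pi_{-1}S$ maps onto the latter group. So the first map in the sequence is onto and the last is injective.

Let $0\neq z\in\cH^{3,1}$. Its image in $\pi_{-2}S$ is non-zero and comes from $\Tot\tau_{\geq1}E^{[\bullet]}$. So this image has Adams filtration at least $4$ and is represented by $\lambda(z)$. No differential hits $H^4(\GG_2,E_2)$, because the only possible source is $\ZZ_2\{\zeta\}$. Theorem~\ref{thm:input} now forces $\lambda(z)=\zeta\wchi\eta$, and this class is non-zero after inverting $v_1$.
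\end{proof}

\subsection{The spectrum $X$}

\begin{thm}\label{thm:X}
There is an $X\in\Pic_2$ with $E_0X\cong\cL$ as Morava modules and $T\wedge X\simeq\Sigma^{12}T$ as $T$-modules.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:L} and~\ref{prop:pi0}, the class of $\cL\otimes E_{12}$ comes from some $c\in\pi^1(\pi_0T^{[\bullet]})^\times$. By \eqref{eq:H31}, its obstruction $\partial c$ lies in $\cH^{3,1}$. By naturality and Lemma~\ref{lem:same},
\[
\lambda(\partial c)=d(\cL\otimes E_{12})=d(\cL).
\]
The second equality holds because $E_{12}=E_0S^{-12}$ is realizable. Propositions~\ref{prop:K1} and~\ref{prop:injective} now give $\partial c=0$.

By \eqref{eq:partial} and descent along $T$, there is an invertible spectrum $X'$ with $T\wedge X'\simeq T$ and $E_0X'\cong\cL\otimes E_{12}$. Put $X=\Sigma^{12}X'$.
\end{proof}

\section{The calculation of $\Pic_2$}

We now determine the image of $\varepsilon$ and then the extension.

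\begin{prop}\label{prop:onto}
The classes $\varepsilon(B)$, $\varepsilon(J_\chi)$ and $\varepsilon(X)$ form a basis of the $2$-primary torsion subgroup $(\ZZ/2)^3$ of $\Pic_2^{\alg}$. The map $\varepsilon$ is onto.
\end{prop}

\begin{proof}
The first two classes are independent by Lemma~\ref{lem:B}. They restrict trivially to $G_{24}$, which has no quotient of order $2$. By Proposition~\ref{prop:L}, the third has order $2$ and restricts non-trivially. This proves the first claim. By Theorem~\ref{thm:BSSW}, the image of $\varepsilon$ has a complement of order at most $2$. The image contains every element of order $2$, so the complement is zero.
\end{proof}

We use the calculation of $\kappa_2$ in the following form.

\begin{thm}[{\cite[\S\S8, 11, 12]{Exotic}}]\label{thm:kappa}
The group $\kappa_2$ has order $2^9$ and exponent $8$. There is a surjection $\kappa_2\to\ZZ/8$ sending $W$ to the residue $m$ for which $E^{hG_{48}}\wedge W\simeq\Sigma^{24m}E^{hG_{48}}$ as $E^{hG_{48}}$-modules, where $G_{48}=G_{24}\rtimes\Gal$. Its kernel is
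\[
\kappa(G_{48})=\kappa(\GG_2^1)\times\langle Q\rangle ,
\]
where $Q$ has order $2$ and $\kappa(\GG_2^1)\cong\ZZ/8\times(\ZZ/2)^2$.
\end{thm}

\begin{lem}\label{lem:order}
The element $2X$ lies in $\kappa_2$ and maps to $1\in\ZZ/8$. The order of $X$ is $16$.
\end{lem}

\begin{proof}
We have $2X\in\kappa_2$ because $\cL^{\otimes2}$ is trivial. Let $m$ be its image. Base change from $E^{hG_{48}}$ to $T$ gives
\[
\Sigma^{24m}T\simeq T\wedge X\wedge X\simeq\Sigma^{24}T.
\]
So $m\equiv1$ modulo $8$, by Proposition~\ref{prop:finite}(2). Since $\kappa_2$ has exponent $8$, the order of $2X$ is exactly $8$.
\end{proof}

This completes the proof of Theorem~\ref{thm:intro-X}.

\begin{thm}\label{thm:pic}
The $2$-primary torsion subgroup of $\Pic_2$ is
\[
\kappa(\GG_2^1)\times\ZZ/2\{B\}\times\ZZ/4\{J_\chi\}\times\ZZ/16\{X\},
\]
and
\[
\Pic_2\cong\ZZ_2^2\times\ZZ/3\times\ZZ/16\times\ZZ/8\times\ZZ/4\times(\ZZ/2)^3 .
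\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:onto}, the $2$-primary torsion subgroup $\Theta$ is an extension of $(\ZZ/2)^3$ by $\kappa_2$. So it has order $2^{12}$. We have $2B=0$, $4J_\chi=2Q=0$ and $16X=0$, which gives a homomorphism
\[
\kappa(\GG_2^1)\times\ZZ/2\times\ZZ/4\times\ZZ/16\longrightarrow\Theta .
\]
Its image contains $\kappa(\GG_2^1)$, $Q$ and $2X$, and these generate $\kappa_2$ by Theorem~\ref{thm:kappa} and Lemma~\ref{lem:order}. The image also maps onto $\Theta/\kappa_2$. So the homomorphism is onto. Its source has order $2^{12}$, so it is an isomorphism.

The odd torsion of $\Pic_2$ maps isomorphically to that of $\Pic_2^{\alg}$, which is $\ZZ/3$. The quotient of $\Pic_2$ by its torsion subgroup is $\ZZ_2^2$, and the torsion subgroup is a direct summand by the remark after Theorem~\ref{thm:BSSW}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
Surjectivity follows from Theorem~\ref{thm:BSSW} and Proposition~\ref{prop:onto}, together with \cite{HMS} for $n=1$. If $p$ is odd, then $\Pic_n^{\alg}$ has no $p$-torsion. So $\kappa_n$ is a pure subgroup of bounded exponent, and hence a summand. If $p=2$, a splitting would give $W\in\kappa_n$ with $2(J_\chi+W)=0$. Then $Q\in2\kappa_n$, contrary to Theorem~\ref{thm:intro-Q}.
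\end{proof}

\begin{rem}
Let $P\in\kappa_2$ be the exotic factor of the Gross--Hopkins dual of the sphere. By \cite[\S12]{Exotic} it maps to $-1\in\ZZ/8$. So $X$ is a square root of the inverse of $P$, modulo $\kappa(G_{48})$. We have not determined whether $P$ itself has a square root.
\end{rem}

\end{document}
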